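# Quantum unique ergodicity of higher rank $C^*$ dynamical systems

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Our aim is to remove the exceptional set from the quantum ergodicity theorem when the acting group is abelian of rank at least two. Zelditch [Z] showed that if the classical limit state $\omega$ of a quantized abelian system is ergodic, then the normal ergodic states tend to $\omega$ along a set of density one. Our main result (Theorem 1) concerns quantized commuting automorphisms of a torus. In higher rank, *every* sequence of invariant states tends to $\omega$, unless the group virtually preserves an isotropic subspace. Consequently operator time averages tend to space averages in norm (Theorem 2). The same principle applies to compact quotients of $\mathbb H^r$, where it gives unique ergodicity up to a weight $2^{-r}$ without Hecke operators (Theorem 3).

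We first fix notation. Let $\sigma$ be the standard symplectic form on $\mathbb R^{2d}$. Put $\mathbb T=\mathbb R^{2d}/\mathbb Z^{2d}$ and $e_k(x)=e^{2\pi i\sigma(k,x)}$. Let $\mathcal A_N$ be the universal $C^*$ algebra generated by unitaries $W(k)$, $k\in\mathbb Z^{2d}$, with
$$W(k)W(k')=e^{\pi i\sigma(k,k')/N}\,W(k+k').$$
For a smooth function $f=\sum\hat f(k)e_k$ we set $\operatorname{Op}(f)=\sum\hat f(k)W(k)$. The group $Sp(2d,\mathbb Z)$ acts by $\alpha_g(W(k))=W(gk)$. A unitary which implements $\alpha_g$ in an irreducible representation of $\mathcal A_N$ is a quantum cat map [H.B]. The integer $N$ is the inverse Planck constant, and the classical limit state is $\omega(f)=\int_{\mathbb T}f\,dx$.

**(0.1) Definition.** Let $\Lambda\subset Sp(2d,\mathbb Z)$ be abelian. A sequence of states $\rho_N$ on $\mathcal A_N$, with $N\to\infty$, is *almost invariant* if
$$\|\rho_N\circ\alpha_g-\rho_N\|=o(1/\log N)\qquad\text{for each }g\in\Lambda .$$
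We call $\Lambda$ *quantum uniquely ergodic* if $\rho_N(\operatorname{Op}(f))\to\omega(f)$ for all such sequences and all $f\in C^\infty(\mathbb T)$.

Joint eigenfunctions of the quantum cat maps define almost invariant states. So do joint quasimodes with error $o(1/\log N)$.

We say that $\Lambda$ has *higher rank* if, for each subgroup $\Lambda'$ of finite index and each nonzero $\Lambda'$-invariant subspace $V\subset\mathbb Q^{2d}$, the image of $\Lambda'$ in $GL(V)$ is not virtually cyclic.

**Theorem 1.** *An abelian group $\Lambda\subset Sp(2d,\mathbb Z)$ of higher rank is quantum uniquely ergodic if and only if no subgroup of finite index preserves a nonzero isotropic subspace of $\mathbb Q^{2d}$.*

*In particular, $\Lambda$ is quantum uniquely ergodic if it contains $\mathbb Z^2$ and all its subgroups of finite index act irreducibly on $\mathbb Q^{2d}$.*

Nothing is assumed about $N$ or about multiplicities. The rank hypothesis cannot be dropped: Faure, Nonnenmacher and De Bièvre [F.N.dB] found eigenfunctions of a single cat map with half their mass on a periodic orbit.

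Unique ergodicity for cat maps has been obtained before in two ways. One may restrict $N$ to a set of density one [K.R.2]. Or one may diagonalize a large group of Hecke operators which changes with $N$, as did Kurlberg and Rudnick [K.R.1] and, in higher dimensions, Kelmer [Ke]. The isotropic obstruction is Kelmer's. The problem of a fixed group of higher rank was studied by Rivière and Wolf [R.W]. They proved that for irreducible actions each limit measure is Lebesgue measure, with weight at least $1/2$, plus a measure of zero entropy. Theorem 1 eliminates the second term. Whether non-atomic invariant measures of zero entropy exist is a form of Furstenberg's conjecture, and we do not need to decide it.

To state the operator version, fix generators $g_1,\dots,g_p$ of $\Lambda$, write $g^t=\prod g_i^{t_i}$, and put
$$\langle A\rangle_L=(2L+1)^{-p}\sum_{t\in\mathbb Z^p\cap[-L,L]^p}\alpha_{g^t}(A).$$

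**Theorem 2.** *Let $\Lambda$ be quantum uniquely ergodic, and let $L_N/\log N\to\infty$. Then for $f\in C^\infty(\mathbb T)$,*
$$\|\langle\operatorname{Op}(f)\rangle_{L_N}-\omega(f)I\|\longrightarrow0 .$$

In [Z] the difference between the time average and the space average is small in a normalized Hilbert–Schmidt sense. Here it is small in norm.

The idea of the proof is as follows. By the measure rigidity theorem of Einsiedler and Lindenstrauss, it suffices to exclude zero entropy. A neighbourhood of a set of zero entropy quantizes to an approximate projection. Two time translates of this projection are almost orthogonal unless their time lag is *resonant* in an arithmetic sense. If $K$ times have no resonant difference, the zero entropy part has weight at most $1/K$. Orthogonality of two translates is the idea behind the bounds $1/2$ of [F.N] and [Br]. The new step is to find $K$ such times for every $K$, far beyond the Ehrenfest time.

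For this we use Schmidt's subspace theorem. Its relevance to periods of cat maps was discovered by Corvaja, Rudnick and Zannier [C.R.Z], following [B.C.Z]. A bound on periods is not enough for us, since resonances occur at every scale between $1$ and $\log N$. We show that they are sparse at each scale, uniformly in their location, and then avoid all scales at once.

On a locally symmetric space we cannot pass the Ehrenfest time. In rank $r$, however, the Ehrenfest region is a cube, and its $2^r$ vertices serve as the $K$ times.

**Theorem 3.** *Let $\Gamma$ be an irreducible, cocompact, torsion-free lattice in $PSL_2(\mathbb R)^r$, $r\ge2$. Give $M=\Gamma\backslash\mathbb H^r$ the normalized volume $d\mathrm{vol}$. Consider a sequence of normalized joint eigenfunctions $\varphi$ of the $r$ partial Laplacians, with all $r$ eigenvalues tending to infinity. Then every weak$^*$ limit of $|\varphi|^2d\mathrm{vol}$ is at least $(1-2^{-r})\,d\mathrm{vol}$.*

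Anantharaman and Silberman [A.S] first obtained Haar components in higher rank without Hecke operators, by combining an entropy bound with measure rigidity. Their bound is at best half the maximal entropy, so it cannot give a weight above $1/2$. For Hecke eigenfunctions see [L]. For $r=2$ with one eigenvalue bounded, see [B.L]. Theorem 3 stops short of the Rudnick–Sarnak conjecture [R.S] for these spaces, and our proof of Theorem 1 gives no rate.

## 1. Quantized toral systems

In this section we set up the calculus, define resonances, and state the two theorems which we quote.

The Weyl relations give, for smooth $f$ and $f'$,
$$\begin{gathered}\operatorname{Op}(f)^*=\operatorname{Op}(\bar f),\qquad \|\operatorname{Op}(f)\operatorname{Op}(f')-\operatorname{Op}(ff')\|=O(1/N),\\ \alpha_g\operatorname{Op}(f)=\operatorname{Op}(f\circ g^{-1}),\qquad W(m)^*\operatorname{Op}(f)W(m)=\operatorname{Op}\big(f(\cdot+m/N)\big).\end{gathered}\tag{1.1}$$
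The error is bounded in terms of $|\hat f|$ and $|\hat f'|$, so it is uniform under translations of $f$ and $f'$. Applying (1.1) to $(c^2-|f|^2)^{1/2}$, with $c>\sup|f|$, shows that $\limsup\|\operatorname{Op}(f)\|\le\sup|f|$. Hence any sequence of states has a subsequence along which $\rho_N(\operatorname{Op}(f))\to\mu(f)$, for a probability measure $\mu$. If the states are almost invariant, then $\mu$ is $\Lambda$-invariant, and we call it a *limit measure*.

For the rest of this section, $\Lambda$ has higher rank and no subgroup of finite index preserves a nonzero isotropic rational subspace.

**(1.2) Definition.** An *irreducible factor* is a pair $(\Lambda',\mathfrak a)$, where $\Lambda'\subset\Lambda$ has finite index and $\mathfrak a\subset\mathbb Z^{2d}$ is a nonzero $\Lambda'$-invariant subgroup such that $V=\mathbb Q\mathfrak a$ is irreducible under $\Lambda'$.

There are countably many irreducible factors. Fix one. The form $\sigma|_V$ is nonzero and its kernel is invariant, so it is nondegenerate. Put
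$$\mathfrak b=\{y\in V:\sigma(\mathfrak a,y)\subset\mathbb Z\}\supset\mathfrak a .$$
The quotient of $\mathbb T$ with characters $e_k$, $k\in\mathfrak a$, is then $\mathbb T_{\mathfrak a}=(V\otimes\mathbb R)/\mathfrak b$.

The image of $\Lambda'$ in $\operatorname{End}(V)$ spans a number field $F$, and we identify $V$ with $F$. Let $n=[F:\mathbb Q]$, and let $v$ run over the $n$ embeddings $F\to\mathbb C$. For $y\in F\otimes\mathbb R$ we write
$$|y|_v=|v(y)|,\qquad |y|=\max_v|y|_v,\qquad \operatorname{Nm}(y)=\prod_v|y|_v .$$
On $\mathfrak b\setminus\{0\}$ the function $\operatorname{Nm}$ is bounded below by a positive constant.

By the rank hypothesis, two elements of $\Lambda'$ act on $F$ as multiplicatively independent units $u_1,u_2$. For $t\in\mathbb Z^2$ put $u^t=u_1^{t_1}u_2^{t_2}$, and let $g^t\in\Lambda'$ be the corresponding element. The functions $\chi_v(t)=\log|u^t|_v$ extend linearly to $\mathbb R^2$. Their sum is zero. By Dirichlet's unit theorem they span the dual of $\mathbb R^2$.

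**(1.3) Definition.** Let $x\in F$ and $\varepsilon>0$. A point $t\in\mathbb Z^2$ is a *resonance of depth $\delta$* for $(x,\varepsilon)$ if there are nonzero $q\in\mathfrak b$ and $y\in F$ such that
$$y\equiv qu^tx\pmod{\mathfrak b},\qquad |y|\le1,\qquad \operatorname{Nm}(y)=e^{-\delta},\qquad |q|\le e^{\varepsilon\delta}.$$

A point may have several depths. The arithmetic content of Theorem 1 is the following statement.

**Separation Lemma.** *For every $K$ there are $\varepsilon\in(0,1)$ and $\ell_0$ with the following property. For $\ell\ge\ell_0$ and $N\ge2$ there are $t_1,\dots,t_K\in\mathbb Z^2$, of size at most $C(K,\ell)\log N$, such that no difference $t_i-t_j$ with $i\ne j$ is a resonance of depth $\ge\ell$ for $(1/N,\varepsilon)$.*

We shall use the following two theorems.

**(1.4) Measure rigidity** ([E.L, Theorem 1.1]). *Let $\Lambda$ be an abelian group of automorphisms of $\mathbb T$ with no virtually cyclic factor, and let $\nu$ be an ergodic invariant probability measure. Then, for some subgroup $\Lambda'$ of finite index, $\nu$ is the average of finitely many $\Lambda'$-invariant probability measures $\nu_j$ with the following property. Each $\nu_j$ is invariant under translation by a closed $\Lambda'$-invariant subgroup $G_j$, and its projection to $\mathbb T/G_j$ has zero entropy for every element of $\Lambda'$.*

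**(1.5) Subspace theorem** (Schmidt, Schlickewei; see [B.G, §7.2]). *For each embedding $v$, let $L_{v,1},\dots,L_{v,p}$ be independent linear forms in $p$ variables over $F$, the same for complex conjugate embeddings. Let $\gamma>0$. Then the nonzero $z\in\mathcal O_F^p$ with*
$$\prod_v\prod_k|L_{v,k}(z)|_v\le\big(\max_k|z_k|\big)^{-\gamma}$$
*lie in finitely many proper subspaces of $F^p$.*

## 2. Quantum unique ergodicity theorems

We prove Theorems 1 and 2 assuming the Separation Lemma, and then prove the lemma. We begin with an elementary inequality.

**(2.1) Lemma.** *If $B_1,\dots,B_K$ are self-adjoint, then*
$$\Big\|\sum B_i^2\Big\|\le\max_i\|B_i\|^2+K\max_{i\ne j}\|B_iB_j\| .$$

*Proof.* For the row $B=(B_1,\dots,B_K)$ we have $\|BB^*\|=\|B^*B\|$, and $B^*B$ is the matrix $(B_iB_j)$. ∎

**(2.2) Proposition.** *Let $\Lambda$ be as in §1, let $\mu$ be a limit measure, and let $\mu_{\mathfrak a}$ be its projection to an irreducible factor. Then $\mu_{\mathfrak a}$ dominates no nonzero $u_1$-invariant measure of zero entropy.*

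*Proof.* Suppose $\mu_{\mathfrak a}\ge w\nu$, where $w>0$ and $\nu$ is a $u_1$-invariant probability measure of zero entropy. Fix $K\ge4/w$, take $\varepsilon$ from the Separation Lemma, and put $\gamma=\varepsilon/2$. We shall take $\ell$ large and then let $N\to\infty$. The constants $C,c$ are independent of $\ell$ and $N$.

*The observable.* Call $v$ *central* if $|u_1|_v=1$. By Kronecker's theorem and the product formula, at least two embeddings are not central. Put
$$Y=\{y\in F\otimes\mathbb R:\ |y|_v\le\tfrac18\text{ for central }v,\quad |y|_v\le e^{-\ell}\text{ for the other }v\}.$$
Take a partition of $\mathbb T_{\mathfrak a}$ of small diameter, and refine it under $u_1^k$ for $|k|\le C\ell$. If two points lie in one atom, their difference has a representative $y$ with $|u_1^ky|\le1/8$ for all these $k$. So each atom lies in a translate of $Y$.

The refined partition has $\nu$-entropy $o(\ell)$. By Markov's inequality, for large $\ell$ a set of $\nu$-measure at least $1/2$ is covered by $J\le e^{\gamma\ell/(4n)}$ translates $x_j+Y$. Choose smooth $b_j\ge0$, supported in the image of $x_j+2Y$, such that $b=\sum b_j$ is at most $1$ and equals $1$ on these translates. Then
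$$\mu(b^2)\ge w/2 .\tag{2.3}$$

*Orthogonality.* Suppose that $t$ is not a resonance of depth $\ge\ell$ for $(1/N,\varepsilon)$. Put $A=\operatorname{Op}(b_j)$ and $B=\alpha_{g^t}\operatorname{Op}(b_{j'})$. We claim that
$$\|AB\|\le Ce^{-\gamma\ell/n}+o(1)\qquad(N\to\infty),\tag{2.4}$$
uniformly in such $t$. Let
$$\mathcal Q=\{q\in\mathfrak a:\ |q|_v\le e^{-\gamma\ell/n}\text{ for central }v,\quad |q|_v\le e^{\gamma\ell}\text{ for the other }v\}.$$
These inequalities define a symmetric convex body of volume at least $ce^{\gamma\ell}$. By van der Corput's form of Minkowski's theorem, $\#\mathcal Q\ge ce^{\gamma\ell}$. For $q\in\mathcal Q$ put $V_q=W(u^tq)=\alpha_{g^t}(W(q))$.

Since $u_1$ preserves $\sigma$, the central subspace is $\sigma$-orthogonal to the sum of the other eigenspaces. Hence $|\sigma(q,y)|\le Ce^{-\gamma\ell/n}$ for $q\in\mathcal Q$ and $y\in2Y$. So $e_q$ is nearly constant on the support of $b_{j'}$, and (1.1) gives
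$$\|V_qB-c_qB\|\le Ce^{-\gamma\ell/n}+o(1),\qquad |c_q|=1 .$$

On the other hand,
$$A_q:=V_q^*AV_q=\operatorname{Op}\big(b_j(\cdot+qu^t/N)\big).$$
These symbols have disjoint supports. Otherwise there would be $q\neq q'$ in $\mathcal Q$ and $y\in4Y$ with $y\equiv(q-q')u^t/N$ modulo $\mathfrak b$. For large $N$ we have $(q-q')/N\notin\mathfrak b$, so $y\ne0$. Moreover
$$|y|\le1,\qquad \operatorname{Nm}(y)\le16e^{-2\ell}\le e^{-\ell},\qquad |q-q'|\le e^{\varepsilon\ell}.$$
Thus $t$ would be a resonance of depth $\geq\ell$.

By (1.1) and Lemma 2.1 it follows that $\|\sum_qA_q^2\|\le1+o(1)$. So for a unit vector $\psi$, in any representation, there is a $q$ with $\|A_qB\psi\|\le(\#\mathcal Q)^{-1/2}+o(1)$. For this $q$,
$$\|AB\psi\|\le\|AV_qB\psi\|+Ce^{-\gamma\ell/n}+o(1)=\|A_qB\psi\|+Ce^{-\gamma\ell/n}+o(1).$$
Since $n\geq 2$, this proves (2.4).

*Conclusion.* Take $t_1,\dots,t_K$ from the Separation Lemma, and put $B_i=\alpha_{g^{t_i}}\operatorname{Op}(b)$. Summing (2.4) over $j$ and $j'$ gives
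$$\|B_iB_{i'}\|\le Ce^{-\gamma\ell/(2n)}+o(1)\qquad(i\ne i').$$
The states are almost invariant and $|t_i|=O(\log N)$, so $\rho_N(B_i^2)\to\mu(b^2)$ for each $i$. By (2.3) and Lemma 2.1,
$$2\le Kw/2\le1+CKe^{-\gamma\ell/(2n)} .$$
This is false for large $\ell$. ∎

### Proof of Theorem 1

Suppose first that no subgroup of finite index preserves a nonzero isotropic subspace. Let $\mu$ be a limit measure. For each irreducible factor, let $\mathcal Z\subset\mathbb T_{\mathfrak a}$ be the Borel set of points which are generic for a $u_1$-ergodic measure of zero entropy. The restriction of $\mu_{\mathfrak a}$ to $\mathcal Z$ is invariant and has zero entropy. So $\mu_{\mathfrak a}(\mathcal Z)=0$ by Proposition 2.2. As there are countably many factors, almost every $\Lambda$-ergodic component $\nu$ of $\mu$ satisfies $\nu_{\mathfrak a}(\mathcal Z)=0$ for all of them.

Apply (1.4) to such a $\nu$. If some $G_j$ were proper, its annihilator in $\mathbb Z^{2d}$ would contain an $\mathfrak a$ such that $(\Lambda',\mathfrak a)$ is an irreducible factor. The projection of $\nu_j$ to $\mathbb T_{\mathfrak a}$ would have zero entropy, and so would be carried by $\mathcal Z$. This is impossible. Hence every $G_j$ equals $\mathbb T$, and $\nu$ is Lebesgue measure. Therefore so is $\mu$.

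Conversely, let $\Lambda'$ have finite index and preserve an isotropic subspace $V\ne0$. The $W(k)$ with $k\in V\cap\mathbb Z^{2d}$ form an abelian group. Compose the conditional expectation onto its $C^*$ algebra with the trivial character. This gives a $\Lambda'$-invariant state with $\rho(W(k))=1$ for $k\in V$ and $\rho(W(k))=0$ otherwise. Its average over $\Lambda/\Lambda'$ is $\Lambda$-invariant, and is at least $[\Lambda:\Lambda']^{-1}$ on each $W(k)$ with $k\in V$. So it does not tend to $\omega$. ∎

### Proof of Theorem 2

We may assume that $f$ is real. If the assertion fails, there are states $\rho_N$ for which $\rho_N(\langle\operatorname{Op}(f)\rangle_{L_N})$ stays away from $\omega(f)$ along a subsequence. But each $\alpha_g$ moves the state $A\mapsto\rho_N(\langle A\rangle_{L_N})$ by $O(1/L_N)$. These states are therefore almost invariant, which is a contradiction. ∎

It remains to prove the Separation Lemma. The main step is to count resonances at a single scale. What matters is that the exponent below is less than $2$, and that the bound is uniform in $x$.

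**(2.5) Lemma.** *There is a constant $C_0$, depending only on $F,\mathfrak b,u_1,u_2$, with the following property. For each integer $L\ge1$ there are $\varepsilon>0$ and $\lambda_0$ such that, for all $\lambda\ge\lambda_0$ and $x\in F$, the following holds. If a square of side $L\lambda$ is divided into $L^2$ equal cells, then at most $C_0L^{3/2}$ cells contain a resonance for $(x,\varepsilon)$ with depth in $[\lambda,2\lambda)$.*

*Proof.* Fix $L$. Suppose that along a sequence with $\varepsilon\to0$ and $\lambda\to\infty$, and with $x$ and the square varying, there are $m_0$ such cells. We must show that $m_0\le CL^{3/2}$. In this proof $C$ and $c$ are independent of $L$ and $m_0$, and we pass to subsequences freely. We attach to the resonances a vector space $\mathcal V$, and bound its dimension from above and from below.

*The space $\mathcal V$.* Choose a resonance $t_i$ in each of the cells, with data $q_i,y_i$. Replacing $x$ by $u^{t_1}x$, we may assume that $|t_i|\le CL\lambda$ and that $t_i/\lambda\to\tau_i$. A unit square contains boundedly many $\tau_i$. So we may retain $m\ge cm_0$ indices for which
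$$\max_v|\chi_v(\tau_i-\tau_j)|>2\qquad(i\ne j).\tag{2.6}$$

The element $\xi_i=x-y_i/(q_iu^{t_i})$ lies in $q_i^{-1}\mathfrak b$. We have $|q_i|\le e^{2\varepsilon\lambda}$ and $\operatorname{Nm}(q_i)\ge c$, so $\log|q_i|_v=o(\lambda)$ for every $v$. Hence there is a positive integer $Q=e^{o(\lambda)}$ such that all $z_i=Q\xi_i$ lie in $\mathcal O_F$.

Each $\log|y_i|_v$ lies in $[-2\lambda,0]$, and their sum over $v$ is at most $-\lambda$. So we may assume that $\lambda^{-1}\log|x-\xi_i|_v\to\beta_{iv}$, where
$$-2\le\beta_{iv}+\chi_v(\tau_i)\le0,\qquad\sum_v\beta_{iv}\le-1 .\tag{2.7}$$
It follows that
$$|z_i-z_j|_v\le\exp\lambda\big(\max(\beta_{iv},\beta_{jv})+o(1)\big).\tag{2.8}$$
By (2.6) and (2.7), $z_i\ne z_j$ eventually when $i\ne j$.

Choose a minimal subspace of $F^m$ containing $(z_1,\dots,z_m)$ for infinitely many terms of the sequence, and keep only those terms. Then a fixed $F$-linear combination of the $z_i$ vanishes either for all terms or for finitely many. Let $\mathcal V$ be the $F$-vector space spanned by the sequences $z_i-z_j$.

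Suppose $U\subset\mathcal V$ is a subspace. For each $v$, let $\{\zeta_{v,k}\}_k$ be a basis of $U$ consisting of sequences $z_i-z_j$, the same basis for conjugate embeddings. Then
$$|\zeta_{v,k}|_v\le e^{\lambda(c_{v,k}+o(1))}\ \text{ for all }v,k\quad\Longrightarrow\quad\sum_{v,k}c_{v,k}\ge0 .\tag{2.9}$$
To see this, regard one of the bases as a sequence of vectors with entries in $\mathcal O_F$. These vectors have size $e^{O(\lambda)}$, and the other bases are fixed systems of independent linear forms in them. If the sum in (2.9) were negative, (1.5) would put infinitely many of the vectors in one proper subspace. This contradicts the choice of subsequence.

*The upper bound.* Choose a set $I$ of $\dim\mathcal V+1$ indices whose differences span $\mathcal V$. For each $v$, let $i(v)\in I$ minimize $\beta_{iv}$, and use the basis $\{z_i-z_{i(v)}:i\in I,\ i\ne i(v)\}$. By (2.7)–(2.9),
$$0\le\sum_v\sum_{i\ne i(v)}\beta_{iv}\le-\#I-\sum_v\beta_{i(v)v}\le-\#I+CL .$$
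Thus
$$\dim\mathcal V\le CL .\tag{2.10}$$

*The lower bound.* We may assume that $m$ exceeds any given constant. Take two independent functionals $\chi',\chi''$ among the $\chi_v$ as coordinates on $\mathbb R^2$. In these coordinates, tile the plane by squares of side $s=C_1L/\sqrt m$. For $C_1$ large we have $s\ge1$, and at most $m/2$ tiles contain a point $\tau_i$. Each tile contains at most $Cs^2$ of the points. Hence at least $cm/s^2$ tiles contain two of them.

Let $S$ be a large integer constant, to be fixed below. Among these tiles, keep those in the most populous class modulo $S$ in both coordinates, and index them by a set $\mathcal J$. Then $\#\mathcal J\ge cm/(Ss)^2$.

For $j\in\mathcal J$, let $p_j$ be the centre of the tile. Let $\zeta_j=z_i-z_{i'}$, where $\tau_i$ and $\tau_{i'}$ are two of the points in the tile. Then $\zeta_j\ne0$ in $\mathcal V$, and
$$|\zeta_j|_v\le\exp\lambda\big(-\chi_v(p_j)+Cs+o(1)\big).\tag{2.11}$$

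Let $\chi$ be $\chi'$ or $\chi''$. Take any subset of $\mathcal J$, and divide it into classes $\mathcal J_1,\dots,\mathcal J_k$ according to the increasing values of $\chi(p_j)$. Consecutive values differ by at least $Ss$. Let $U_a$ be the span of the $\zeta_j$ with $j\in\mathcal J_a$, and let $U=\sum U_a$. We claim that
$$\sum_a\dim U_a\le2\dim U .\tag{2.12}$$

Write $U_{\le a}$ and $U_{>a}$ for the partial sums, and put $d_a=\dim(U_{\le a}\cap U_{>a})$. Select a basis $\mathcal B^-$ of $U$ from the $\zeta_j$ greedily, taking the classes in increasing order. Select $\mathcal B^+$ in the same way, in decreasing order. The numbers of elements of $\mathcal B^+$ and $\mathcal B^-$ in the classes after the $a$-th are $\dim U_{>a}$ and $\dim U-\dim U_{\le a}$. They differ by $d_a$. Summation by parts gives
$$\sum_{\mathcal B^+}\chi(p_j)-\sum_{\mathcal B^-}\chi(p_j)\ge Ss\sum_ad_a .$$

Now apply (2.9) and (2.11). Use $\mathcal B^+$ at one embedding with $\chi_v=\chi$ and at its conjugate, and use $\mathcal B^-$ at all the others. Since $\sum_v\chi_v=0$, we obtain
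$$0\le-Ss\sum_ad_a+Cns\dim U .$$
Fix $S\ge Cn$. Then $\sum d_a\le\dim U$. Finally,
$$\sum_a\dim U_a-\dim U=\sum_a\dim(U_{\le a}\cap U_{a+1})\le\sum_ad_a ,$$
and (2.12) follows.

Apply (2.12) to $\mathcal J$ with $\chi'$, and then to each resulting class with $\chi''$. The final classes are single elements, so $\#\mathcal J\le4\dim\mathcal V$. Hence $\dim\mathcal V\ge cm^2/L^2$. With (2.10) this gives $m^2\le CL^3$. ∎

Finally we give the

### Proof of the Separation Lemma

We use nested squares, as in Schmidt's games [Sch]. Distances are in the supremum norm. Let $H$ be a large power of $2$, depending on $K$. Choose $\varepsilon<1$ and $\ell_0\geq 4$ so that Lemma 2.5 applies for all $L\le2H^5$ and $\lambda\ge\ell_0$. Put $\ell_k=H^{4k}\ell$. We construct points $t_1,\dots,t_K$ satisfying
$$(*)_k\qquad\text{for }i\ne j,\text{ no resonance of depth }\ge\ell_k\text{ lies within }H\ell_k\text{ of }t_i-t_j,$$
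by descending induction on $k$.

For $x=1/N$, the element $y$ of Definition 1.3 is a nonzero element of $N^{-1}\mathfrak b$. So all depths are at most $n\log N+C$. At the first $k$ for which $\ell_k$ exceeds this bound, $(*)_k$ holds with all $t_i=0$.

Assume $(*)_k$ with $k\ge1$. Fix $i\ne j$, and let $\Sigma$ be the square of side $2H\ell_k$ centred at $t_i-t_j$. Call a lattice point *bad* if it is within $H\ell_{k-1}$ of a resonance in $\Sigma$ of depth $\ge\ell_{k-1}$. Such a resonance has depth less than $\ell_k$.

Apply Lemma 2.5 with $\lambda=2^a\ell_{k-1}<\ell_k$ and $L=2H\ell_k/\lambda$, and sum over $a\geq0$. The number of bad points, divided by $(H\ell_k)^2$, is at most
$$C\sum_\lambda\Big(\frac{H\ell_k}{\lambda}\Big)^{3/2}\Big(\frac{\lambda+H\ell_{k-1}}{H\ell_k}\Big)^2\le C\big(H^{-1/2}+H^{15/2}H^{-8}\big)\le CH^{-1/2}.$$

Now add to each $t_i$ an independent, uniformly distributed lattice vector of norm at most $H\ell_k/4$. The $H\ell_{k-1}$-neighbourhood of each new difference lies in the corresponding $\Sigma$. The probability that some new difference is bad is at most $CK^2H^{-1/2}$, which is less than $1$ for large $H$. So some choice satisfies $(*)_{k-1}$.

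Condition $(*)_0$ contains the assertion. The displacements are bounded by a geometric series with sum at most $C(K,\ell)\log N$. ∎

**(2.13) Example.** Let
$$A=\begin{pmatrix}0&-I\\ I&S\end{pmatrix}\in Sp(4,\mathbb Z),\qquad S=\begin{pmatrix}0&3\\3&-1\end{pmatrix}.$$
The characteristic polynomial $P(z)=z^4+z^3-7z^2+z+1$ is irreducible, and its roots have distinct moduli. So every nontrivial power of $A$ is irreducible. Since $P(2)=-1$, the matrix $B=(A-2I)(A^{-1}-2I)^{-1}$ lies in $Sp(4,\mathbb Z)$. It contracts one expanding eigenvector of $A$ and expands the other, so $A$ and $B$ generate $\mathbb Z^2$. By Theorem 1, all joint eigenfunctions of their two quantizations become equidistributed.

## 3. Continuous time systems $(G=\mathbb R^r)$

In this section we prove Theorem 3. Let $X=\Gamma\backslash PSL_2(\mathbb R)^r$, with Haar probability measure $dg$. Let $\mathcal R$ denote right translation on $L^2(X)$. In one factor we use the Möbius maps
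$$n_+(x):b\mapsto b+x,\qquad n_-(x):b\mapsto\frac b{1+xb},\qquad a_t:b\mapsto e^{-t}b .$$
They satisfy $a_{-t}n_\pm(x)a_t=n_\pm(e^{\pm t}x)$. For $t,x\in\mathbb R^r$ and $\kappa\in\{\pm1\}^r$, we write $a_t$ and $n_\kappa(x)$ for the products over the factors. Products of vectors are taken coordinatewise.

### (A) The microlocal lift

This is a version of the lift of Zelditch, Wolpert and Lindenstrauss (see [L]). Write the eigenvalues as $\frac14+\lambda_j^2$, and put $h_j=(2\lambda_j)^{-1/2}=e^{-T_j}$. The function $\varphi$ generates a tensor product of principal series representations
$$\pi_\lambda(g)w(b)=|(g^{-1})'(b)|^{1/2+i\lambda}\,w(g^{-1}b).$$
Rescaling each $b_j$ by $h_j$, we obtain an isometry $\iota:L^2(\mathbb R^r)\to L^2(X)$ under which $\mathcal R$ acts in each factor by
$$\begin{aligned}n_+(hx)&:\ w\mapsto w(b-x),\\ n_-(h\xi)&:\ w\mapsto|1-h^2\xi b|^{-1-2i\lambda}\,w\big(b/(1-h^2\xi b)\big),\\ a_t&:\ w\mapsto e^{i\lambda t}D_tw,\qquad D_tw=e^{t/2}w(e^tb).\end{aligned}$$
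For $z=(x,\xi)\in\mathbb R^{2r}$ put $p(z)=n_+(hx)n_-(h\xi)$ and $W_zw(b)=e^{i\xi\cdot(b-x)}w(b-x)$. Then for fixed $w$,
$$\|\mathcal R(p(z))\iota w-\iota W_zw\|\to0,\qquad\text{locally uniformly in }z .\tag{3.1}$$

Let $w_0$ be the normalized Gaussian, and put
$$\Phi=\iota w_0,\qquad \nu_t(f)=\int_Xf(ga_t)\,|\Phi(g)|^2\,dg .$$
Let $H_j,N_j^\pm$ be the generators of $a$ and $n_\pm$ in the $j$-th factor. By the formulas above, $\Psi=\mathcal R(a_{-t})\Phi$ satisfies
$$\|(H_j-i\lambda_j)\Psi\|\le C,\qquad\|N_j^\pm\Psi\|\le C\lambda_j^{1/2}e^{|t_j|}.$$

The Casimir operator $\Omega_j=H_j^2+c(N_j^+N_j^-+N_j^-N_j^+)$ is symmetric and acts on $\Psi$ by a real scalar. So $([\Omega_j,f]\Psi,\Psi)=0$ for $f\in C^\infty(X)$. The leading term in this identity is $2i\lambda_j\nu_t(H_jf)$, and the others are bounded by the estimates just given. Hence
$$|\partial_{t_j}\nu_t(f)|=|\nu_t(H_jf)|\le C_f\,e^{|t_j|-T_j}.$$
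Pass to a subsequence along which $\nu_0\to\nu$. Then $\nu$ is invariant under all $a_t$, and for $s>0$,
$$|\nu_t(f)-\nu(f)|\le C_fe^{-s}+o(1)\qquad\text{whenever all }|t_j|\le T_j-s .\tag{3.2}$$

We check that $\nu$ projects to $\lim|\varphi|^2d\mathrm{vol}$. Let $\varphi_k$, $k\in\mathbb Z^r$, be the orthonormal weight vectors in the range of $\iota$, with $\varphi_0=\varphi$. The $j$-th raising operator sends $\varphi_k$ to a multiple of $\varphi_{k+e_j}$, of modulus at least $c\lambda_j$. For $f\in C^\infty(M)$, integration by parts therefore gives
$$(f\varphi_{k+e_j},\varphi_{k+e_j})=(f\varphi_k,\varphi_k)+O(1/\lambda_j).$$
Write $\Phi=\sum\gamma_k\varphi_k$. The bounds on $N_j^\pm\Phi$ give $\sum k_j^2|\gamma_k|^2=O(\lambda_j)$. So
$$\nu_0(f)=\sum|\gamma_k|^2(f\varphi_k,\varphi_k)=(f\varphi,\varphi)+o(1).$$

### (B) The part of zero entropy

We use Lindenstrauss's theorem [L, Theorem 1.1]. Consider a probability measure on $X$ which is invariant under the $j$-th diagonal flow, has positive entropy on almost every ergodic component of that flow, and is recurrent under the other factors. The theorem says that it is invariant under the $j$-th factor. As $\Gamma$ is irreducible, it is then Haar measure.

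For a measure invariant under all $a_t$, recurrence is automatic. So each $\mathbb R^r$-ergodic component of $\nu$ is either Haar measure or has zero entropy for all $r$ coordinate flows. Thus
$$\nu=(1-\theta)\,dg+\theta\nu',$$
where $\nu'$ has zero entropy for these flows. We must show that $\theta\le2^{-r}$.

Let $\mathcal U_0$ be a product of small symmetric open neighbourhoods of the identity, such that no nontrivial element of $\mathcal U_0^3$ fixes a point of $X$. Put
$$\mathcal U=\bigcap_{t\in[-\ell,\ell]^r}a_t\,\mathcal U_0\,a_{-t}.$$
Take a partition of small diameter, and refine it under each coordinate flow at the integer times $|k|\le\ell+1$. The result has $\nu'$-entropy $o(\ell)$, and each atom lies in a set $g\,\mathcal U$.

Hence, given $\eta>0$, for large $\ell$ there is an open set $B=\bigcup_{i\le J}g_i\mathcal U$ with $J\le e^{\ell/4}$ and $\nu(B)>\theta-\eta$. Fix a smooth $f$ with $0\le f\le1_B$ and $\nu(f)>\theta-\eta$.

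### (C) Orthogonality of the vertices

Let $\mathcal F_\kappa$ be the unitary Fourier transform in those variables for which $\kappa_j=-1$. For $g\in X$, define a projection on $L^2(\mathbb R^r)$ by
$$P_\kappa(g)=\mathcal F_\kappa^{-1}1_E\mathcal F_\kappa,\qquad E=\{y\in\mathbb R^r:g\,n_\kappa(y)\in B\}.$$

**(3.3) Lemma.** *If $\kappa\ne\kappa'$, then $\|P_\kappa(g)P_{\kappa'}(g')\|\le Ce^{-\ell/4}$ for all $g,g'\in X$.*

*Proof.* The variables with $\kappa_j=\kappa'_j$ are parameters, and we fix them. In the remaining $m\ge1$ variables, one projection is a multiplication $1_E$ and the other is a Fourier multiplier $1_{E'}(D)$. Up to reflections, $E$ and $E'$ each have the form $\{y\in\mathbb R^m:g''n(y)\in B\}$, where $n(y)$ is a product of one group $n_\pm$ from each of $m$ factors.

Put $R=e^{\ell/2}$. We first show that a cube of side $R$ meets such a set inside $J$ balls of radius $1/R$. Suppose $g''n(y)=g_i\beta$ and $g''n(y')=g_i\beta'$, with $\beta,\beta'\in\mathcal U$ and $y,y'$ in the cube. Then $\beta\,n(y'-y)\,\beta'^{-1}$ fixes $g_i$. Conjugate by an $a_t$, with $t\in[-\ell,\ell]^r$, which contracts $n(\cdot)$ by $e^{-\ell}$. The result lies in $\mathcal U_0^3$ and fixes a point, so it is trivial. Thus $n(y'-y)\in\mathcal U^2$. Conjugating in the opposite direction gives $|y'-y|\le Ce^{-\ell}\le1/R$.

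Now choose a Schwartz function $\phi\ge0$, at least $1$ on the unit ball, with compactly supported Fourier transform. Let $\psi$ be the convolution of $R^m\phi(R\,\cdot)$ with the indicator of the $1/R$-neighbourhood of $E$. Then $\psi\ge c$ on $E$, and its spectrum lies in a ball of radius $CR$. Its integral over any cube of side $R$ is at most $CJR^{-m}$.

If $u'$ has spectrum in a ball of radius $1/R$, then the sum of $\sup|u'|^2$ over a tiling by cubes of side $R$ is at most $CR^{-m}\|u'\|^2$. Hence
$$\int\psi|u'|^2\le CJR^{-2m}\|u'\|^2 .$$

Let $u$ have spectrum in $E'$. Split the spectrum into cubes of side $R$. Each piece interacts with boundedly many others in $\int\psi|u|^2$. Each piece is in turn an orthogonal sum of at most $J$ functions $u'$ as above. By the Schwarz inequality,
$$\int_E|u|^2\le CJ^2R^{-2m}\|u\|^2\le Ce^{-\ell/2}\|u\|^2 .\qquad∎$$

### (D) Proof of Theorem 3

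Put $t_\kappa=\kappa T$ and $w_\kappa=D_{s\kappa}w_0$. Then $\mathcal F_\kappa w_\kappa$ is a Gaussian of width $e^{-s}$ in every variable, and
$$\nu_{t_\kappa-s\kappa}(f)=\int_Xf(ga_{t_\kappa})\,|\iota w_\kappa(g)|^2\,dg .\tag{3.4}$$
Let $z_\kappa\in\mathbb R^r$ have $j$-th coordinate $x_j$ if $\kappa_j=1$, and $\xi_j$ if $\kappa_j=-1$. Then, locally uniformly in $z$,
$$a_{-t_\kappa}\,p(z)\,a_{t_\kappa}\longrightarrow n_\kappa(z_\kappa).\tag{3.5}$$

For large $L$, let $\Pi$ be the product of the multiplication operator and the Fourier multiplier defined by the indicator of $[-L-\sqrt L,L+\sqrt L]^r$. Then
$$\|\Pi\|_{HS}^2=(2\pi)^{-r}(2L+2\sqrt L)^{2r}.$$
As $L\to\infty$, we have $\|\Pi W_zw_\kappa-W_zw_\kappa\|\to0$ uniformly for $z\in[-L,L]^{2r}$. The Hilbert–Schmidt operator $\iota\Pi$ has a kernel: there are $U_g\in L^2(\mathbb R^r)$ with
$$\iota\Pi w(g)=(w,U_g),\qquad\int_X\|U_g\|^2dg=\|\Pi\|_{HS}^2 .$$

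In (3.4), replace $g$ by $gp(z)$ and average over $z\in[-L,L]^{2r}$. Use (3.1) and (3.5), and then enlarge the region of integration to $\mathbb R^{2r}$. We get
$$\nu_{t_\kappa-s\kappa}(f)\le(2L)^{-2r}\int_X\int_{\mathbb R^{2r}}f\big(ga_{t_\kappa}n_\kappa(z_\kappa)\big)\,|(W_zw_\kappa,U_g)|^2\,dz\,dg+o(1).$$
Here $o(1)$ refers to letting the eigenvalues tend to infinity, and then $L\to\infty$.

Integrate over the $r$ variables complementary to $z_\kappa$. By Plancherel's theorem, the inner integral equals
$$(2\pi)^r\int\big(f(ga_{t_\kappa}n_\kappa(\cdot))*|\mathcal F_\kappa w_\kappa|^2\big)(y)\,|\mathcal F_\kappa U_g(y)|^2\,dy .$$
Since $f$ is Lipschitz and $f\le1_B$, this is at most
$$(2\pi)^r\Big(\big(P_\kappa(ga_{t_\kappa})U_g,U_g\big)+C_fe^{-s}\|U_g\|^2\Big).$$

The vector $U_g$ is the same for all $\kappa$. We may therefore sum over $\kappa$ and apply Lemmas 2.1 and 3.3. With (3.2), after letting the eigenvalues, $L$ and $s$ tend to infinity in that order, we find
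$$2^r(\theta-\eta)\le2^r\nu(f)\le1+C2^re^{-\ell/4}.$$
Letting $\ell\to\infty$ and $\eta\to0$ gives $\theta\le2^{-r}$. By (A), the theorem follows on projecting $\nu$ to $M$. ∎
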